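\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\CA}{\mathcal{CA}}
\newcommand{\EX}{\mathcal{EX}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\eps}{\epsilon}
\newcommand{\lam}{\lambda}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\erf}{erf}

\title{Cutoff for the biased card shuffling at every bias}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A deck of $N$ cards is shuffled by repeatedly choosing two neighboring
cards and putting them in increasing order with probability $p$, and in
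decreasing order otherwise. Benjamini, Berger, Hoffman and Mossel showed
that $O(N^2)$ steps suffice for fixed $p\ne1/2$, and the sharp asymptotics
are now known for each fixed $p$. We let $p$ depend on $N$ in an arbitrary
way and prove cutoff after $N(2bN+\log N)/(b^2+\pi^2N^{-2})$ steps, where
$b=|2p-1|$. When $bN=o(\log N)$, which includes the unbiased shuffle, we
show that the cutoff profile is Gaussian. We also prove the conjecture of
Labb\'e and Lacoin on the exclusion process with $k$ particles and bias of
order $(\log k)/N$, and extend it to positive densities. The upper bounds
come from dominating the shuffled deck by a small translate of its
stationary measure.
\end{abstract}

\section{Introduction}

Shuffling by adjacent transpositions is one of the few Metropolis
algorithms whose rate of convergence can be found exactly. This has been
done when the shuffle has no bias and when its bias is constant. The two
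answers have different orders of magnitude and unrelated proofs. In this
paper we find the mixing time for all biases at once.

\subsection{The biased card shuffling chains}

\begin{defn}
Let $0\le p\le1$ and $q=1-p$. An {\bf update} at $x$ of a deck
$\sigma\in S_N$ tosses a coin with probability $p$ of heads. It puts the
cards $\sigma(x),\sigma(x+1)$ in increasing order on heads and in
decreasing order on tails. In the chain $\CA(N,p)$ each
$x\in\{1,\dots,N-1\}$ is updated at rate $1$. In the discrete time chain
$\CA_d(N,p)$ each step updates a uniformly chosen $x$.
\end{defn}

Both chains are reversible for the Mallows measure $\pi$, which is
proportional to $(q/p)^{\mathrm{inv}(\sigma)}$. We call $b=|p-q|$ the
{\bf bias}. Throughout, $p$ may depend on $N$.

\subsection{Main results}

Let $P_t$ be the semigroup of $\CA(N,p)$, let $\|\cdot\|$ be total
variation distance, and put
\[
d(t)=\max_\sigma\|\delta_\sigma P_t-\pi\|,\qquad
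\tau(\eps)=\inf\{t:d(t)\le\eps\}.
\]

\begin{thm}\label{thm:main}
For every sequence $p=p_N\in[0,1]$ and every $\eps\in(0,1)$,
\[
\tau(\eps)=(1+o(1))\,\frac{2bN+\log N}{b^2+\pi^2N^{-2}}.
\]
\end{thm}

\begin{cor}\label{cor:discrete}
For every sequence $p_N$ and every $\eps\in(0,1)$, the $\eps$-mixing time
of $\CA_d(N,p)$ is $(1+o(1))N(2bN+\log N)/(b^2+\pi^2N^{-2})$.
\end{cor}

For weak bias we can say more.

\begin{thm}\label{thm:window}
If $b=o(N^{-1/2})$, then for every $\eps\in(0,1)$,
\[
\tau(\eps)=\frac{2bN+\log N+O(\log(bN+\log N))}{b^2+\pi^2N^{-2}}.
\]
\end{thm}

For $1/2\le p<1$ set
\[
\lam=\frac pq,\qquad \gamma_j=1-2\sqrt{pq}\cos\frac{\pi j}N,\qquad
\chi(t)=\sum_{i=1}^{N-1}\lam^i\,\sum_{j=1}^{N-1}e^{-2\gamma_jt}.
\]

\begin{thm}\label{thm:profile}
If $p\ge1/2$ and $bN=o(\log N)$, then
\[
\sup_{t\ge0}\Big|d(t)-\erf\big(\sqrt{\chi(t)/8}\,\big)\Big|\to0.
\]
In particular, for $p=1/2$ and $s\in\mathbb R$,
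$d\big(N^2(\log N+s)/\pi^2\big)\to\erf\big(e^{-s/2}/\sqrt8\big)$.
\end{thm}

\subsection{Motivations and related results}

Diaconis and Ram \cite{DR} conjectured that $\tau=O(N)$ for fixed
$p\ne1/2$, and Benjamini, Berger, Hoffman and Mossel \cite{BBHM} proved
it. Labb\'e and Lacoin \cite[Theorem 1]{LL1} then proved that
\begin{equation}\label{eq:LL1}
\tau(\eps)\sim2N/b\quad\text{for every fixed $p\in(1/2,1]$ and
$\eps\in(0,1)$.}
\end{equation}
For fixed $p>1/2$, Zhang \cite{Zhang} showed that the window is $N^{1/3}$
and the profile is GOE Tracy--Widom, as conjectured by Bufetov and Nejjar
\cite{BN}. For $p=1/2$, Wilson \cite{Wilson} found the order $N^2\log N$
and Lacoin \cite{Lac} proved cutoff. Cutoff for the unbiased shuffle was
recently obtained on the cycle \cite{Defant} and with inhomogeneous rates
\cite{TY}.

For vanishing bias, Levin and Peres \cite{LP} found the order of the mixing
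time of the exclusion process. Labb\'e and Lacoin \cite{LL2} proved cutoff
for that process outside a crossover regime. They remark that their
analysis should also cover the shuffle when $bN\gg\log N$, and that weaker
biases seem much more difficult. To our knowledge, cutoff for the shuffle
was open whenever $0<bN=O(\log N)$.

Gaussian profiles are known for exclusion on the circle \cite{LacCircle}
and for the Rudvalis shuffle \cite{Jiang}. The profile of the unbiased
adjacent transposition shuffle is listed as unknown in
\cite[Table 1]{Zhang}, and we know of no later determination of it.

\subsection{The asymmetric exclusion process}

\begin{defn}
The process $\EX(N,k,p)$ is the image of $\CA(N,p)$ under the map
$\xi_i=1_{\{\sigma(i)\le k\}}$. Sites with $\xi_i=1$ carry
{\bf particles}, and the others are {\bf holes}. We write $d_k(t)$ and
$\tau_k(\eps)$ for its worst case distance and mixing time.
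\end{defn}

Clearly $\tau_k\le\tau$. By \cite[Theorem 1]{LL2}, if $k\to\infty$,
$k/N\to\alpha\le1/2$, $b\to0$ and $bN/\log k\to\infty$, then
\begin{equation}\label{eq:LL2}
\tau_k(\eps)\sim(\sqrt\alpha+\sqrt{1-\alpha})^2N/b
\quad\text{for every }\eps\in(0,1).
\end{equation}
The same paper treats $bN/\log k\to0$. We settle the regime in between.

\begin{thm}\label{thm:ex}
Suppose that $k\le N/2$, $k\to\infty$, $k/N\to\alpha$ and
$bN/\log k\to\beta\in(0,\infty)$. Then for every $\eps\in(0,1)$,
\[
\frac{\tau_k(\eps)\log k}{N^2}\to T_*:=
\begin{cases}
\dfrac2\beta+\dfrac1{\beta^2}&\text{if }\ \alpha+\frac1{2\beta}\ge1-\alpha,\\[3mm]
\dfrac1\beta\Big(\sqrt{\alpha+\tfrac1{2\beta}}+\sqrt{1-\alpha}\Big)^2
&\text{otherwise.}
\end{cases}
\]
\end{thm}

The case $\alpha=0$ is the conjecture in \cite[Section 2.3]{LL2}. No
formula was proposed there for $\alpha>0$.

\subsection{Remarks on analytic techniques}

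The Hopf--Cole transform \cite{Gartner,LP,LL1} gives the decay of the
expected heights of the deck. Waiting until the expected height differences
are smaller than $1$ gives the wrong constant once $bN=O(\log N)$. The deck
is already mixed when these differences fall below the equilibrium
fluctuations. For exclusion this is exploited in \cite{LL2} by a coupling
that has no counterpart for permutations.

We follow Lacoin \cite{Lac} in using the censoring inequality of Peres and
Winkler \cite{PW} to reduce the problem to the heights on a coarse grid.
For $p=1/2$ a grid of bounded size is enough. With a bias the grid must
grow with $N$, and some of its cells are almost empty. The new step is to
compare the heights on the grid with a deterministic translate of the
stationary heights. This loses only a power of the number of cells, and for
weak bias it can be made to lose nothing.

\subsection{Road Map}
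\begin{enumerate}
\item Section \ref{sec:coupling} introduces heights and couplings, and
shows that the reversed deck is the worst initial state.
\item Section \ref{sec:mallows} shows that the stationary heights on a grid
are almost invariant under small translations.
\item Section \ref{sec:censor} turns this into an upper bound on the
distance to equilibrium. Section \ref{sec:lower} gives a lower bound.
\item Section \ref{sec:gauss} contains the Gaussian approximation needed
for the profile.
\item Section \ref{sec:proofs} proves the theorems. The results
\eqref{eq:LL1} and \eqref{eq:LL2} are used only there, for
$b>N^{-2/3}$.
\end{enumerate}

\section{Coupling card shuffling to exclusion processes}\label{sec:coupling}

Reversing the positions exchanges $p$ and $q$, so we take $p\ge1/2$. For
fixed $N$ the functions $d$, $d_k$ and $\chi$ are continuous in $p$, so we
may exclude $p=1/2$. The value $p=1$ appears only in Section
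\ref{sec:proofs}. Put
\[
\theta=\log\lam,\quad \Lambda=1+\theta N,\quad \mu=\Lambda/N,\quad
\gamma=\gamma_1,\quad [r]=1+\lam^{-1}+\dots+\lam^{-(r-1)}.
\]
The letters $c,C$ denote positive constants, and ``w.h.p.'' means with
probability tending to $1$. For $\theta\le1$ we have
\begin{equation}\label{eq:taylor}
\theta=2b+O(b^3),\qquad
2\gamma=(b^2+\pi^2N^{-2})(1+O(b^2+N^{-2})),\qquad \gamma\asymp\mu^2.
\end{equation}

For $0\le x,k\le N$ define the {\bf height}
\[
H(x,k)=\#\{i\le x:\sigma(i)>k\}+\#\{i>x:\sigma(i)\le k\}=|x-k|+2h(x,k).
\]
Thus $h$ is the smaller of the two counts, and
$h\le\hat k:=\min(k,N-k)$. Inverting $\sigma$ preserves $\pi$ and exchanges
$x$ and $k$. The path $H(\cdot,k)$ has steps $\pm1$ and encodes
$\EX(N,k,p)$. We call $x$ a {\bf corner} of this path if
$H(x-1,k)=H(x+1,k)$.

We order decks by their heights. The minimum $\bot$ is the identity. The
maximum $\top$ is the reversed deck, with $H^\top(x,k)=N-|N-x-k|$. We use
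the same symbols for their projections. An update at $x$ replaces $H(x,k)$
by
\begin{equation}\label{eq:update}
\max_\pm H(x\pm1,k)-1\ \text{ on heads},\qquad
\min_\pm H(x\pm1,k)+1\ \text{ on tails}.
\end{equation}
In the {\bf canonical coupling} all decks use the same clocks and coins. By
\eqref{eq:update} it preserves the order of the paths $H(\cdot,k)$ for each
$k$ separately. Superscripts $\top,\bot,\pi$ indicate the initial state.

Let $R_x$ be the kernel of one update at $x$. It is conditional expectation
under $\pi$ on pairs of decks that differ by a swap at $x$. The next lemma
is a form of the Hecke algebra symmetry used in \cite{DR,BN,Zhang}.

\begin{lemma}\label{lem:worst}
For $\CA(N,p)$ and $\CA_d(N,p)$, the distance to $\pi$ at any time is
largest for the initial state $\top$.
\end{lemma}

\begin{proof}
Let $L_j$ be conditional expectation under $\pi$ on pairs of decks that
differ by exchanging the cards $j$ and $j+1$. An orbit of this exchange and
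the swap at $x$ has two or four elements. In the first case $L_j=R_x$ on
the orbit, and in the second $\pi$ is a product measure on it. So $L_j$
commutes with $R_x$.

The matrix $T_j=I+(L_j-I)/p$ is a Markov kernel that preserves $\pi$. It
exchanges $j$ and $j+1$ surely if they are inverted. Every deck is reached
from $\top$ by such exchanges, so $\delta_\sigma=\delta_\top T$ for some
product $T$ of the $T_j$. If $P$ is the transition kernel for the given
time, then $\delta_\sigma P-\pi=(\delta_\top P-\pi)T$.
\end{proof}

\begin{lemma}[Censoring \cite{PW,Lac}]\label{lem:censor}
Start the shuffle or the exclusion process at $\top$. Omitting the updates
in a deterministic set of places and times cannot decrease the probability
of an increasing event, nor the distance to $\pi$. The same holds from
$\bot$ with the order reversed.
\end{lemma}

\begin{proof}
Each $R_x$ is self-adjoint and preserves increasing functions, so the
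density with respect to $\pi$ stays increasing. Since $R_x$ averages over
two comparable states, $\pi(gR_xf)\le\pi(gf)$ for increasing $f$ and $g$.
Restoring the omitted updates one at a time gives the first claim. The
second follows, because the distance for the uncensored chain is attained
on an increasing event.
\end{proof}

From now until Section \ref{sec:proofs} we assume $\theta\le1$. Put
\[
w=\lam^{|x-k|/2},\qquad Z=\lam^{H/2}=w\lam^h,\qquad u=\E_\pi Z,\qquad
U=\frac{Z-u}{\lam-1}.
\]
By \eqref{eq:update}, $R_xZ(x,k)=\sqrt{pq}\,(Z(x-1,k)+Z(x+1,k))$. So the
generator acts on $Z(\cdot,k)$ as the operator
\[
\A g(x)=\sqrt{pq}\,(g(x-1)+g(x+1))-g(x),\qquad 0<x<N.
\]
Let $G_t$ be the semigroup of $\A$ with zero boundary values, and let
$\G=\int_0^\infty G_t\,dt$. Then $\A u=0$ and $\E U_t=G_tU_0$. The path
$H^\top(\cdot,k)$ has a single corner, at $N-k$, where
$\A Z^\top=-b\lam^{N/2}$. Hence
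\begin{equation}\label{eq:Utop}
U^\top(x,k)=q\lam^{N/2}\,\G(x,N-k).
\end{equation}
The eigenfunctions of $G_t$ are $\sin(\pi jx/N)$, with eigenvalues
$e^{-\gamma_jt}$, and $\gamma_j-\gamma\asymp(j^2-1)/N^2$. This gives
\begin{equation}\label{eq:heat}
G_t(x,y)\le Ce^{-\gamma t}\big(N^{-1}+(1+t)^{-1/2}\big),\qquad
\sum_yG_t(x,y)\le Ce^{-\gamma t}.
\end{equation}
For $t\le N^2$ the second bound comes instead from
$\sum_yG_t(x,y)\le e^{-(1-2\sqrt{pq})t}$.

Let $\Delta_t=\E[h^\top_t-h^\bot_t]$. In a monotone coupling
$Z_t^\top-Z_t^\bot\ge\theta w(h_t^\top-h_t^\bot)$, while
$Z^\top_0-Z^\bot_0\le\theta\hat kZ_0^\top$. Therefore
\begin{equation}\label{eq:Delta}
\Delta_t(x,k)\le\frac{\hat k}{w(x,k)}\sum_yG_t(x,y)\lam^{(N-|N-k-y|)/2}
\le\frac{C\hat k\lam^{N/2}e^{-\gamma t}}{w(x,k)}.
\end{equation}
Summing over $x$ and $k$ bounds the probability that the canonical coupling
has not coalesced, so
\begin{equation}\label{eq:crude}
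d(t)\le CN^3\lam^{N/2}e^{-\gamma t}.
\end{equation}

For the exclusion process we also need the coupling of \cite{Lac,LL2}. We
drop $k$ from the notation. Attach a clock and a coin to every pair
$(x,j)$. When this clock rings, update at $x$ those paths with
$H(x-1)=H(x+1)=j$. This coupling is monotone. Let $H\le H'$ be the paths
started from $\bot$ and $\top$, and put
\[
\mathsf A=\sum_x\frac{Z'(x)-Z(x)}{\lam-1},\qquad
\mathsf B=\sum_{\substack{x\text{ a corner of }H\\H(x)<H'(x)}}w(x)^2.
\]

\begin{lemma}\label{lem:area}
Every maximal interval on which $H<H'$ contains a corner of $H$. Moreover
\[
\E\Big[\int_t^\infty\mathsf B_s\mathsf A_s^{-3/2}1_{\{\mathsf A_s>0\}}\,ds
\ \Big|\ \mathcal F_t\Big]\le C\sqrt{\mathsf A_t}.
\]
\end{lemma}

\begin{proof}
The path $H$ enters such an interval by a down step and leaves it by an up
step, which gives the first claim. The drift of $\mathsf A$ is nonpositive,
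since $\sum_x\A g(x)\le0$ for $g\ge0$ vanishing at $0$ and $N$. Each corner
$x$ counted in $\mathsf B$ flips, leaving $H'$ unchanged, at rate at least
$q$. This changes $\mathsf A$ by an amount whose absolute value is between
$w(x)$ and $\mathsf A$. Apply Taylor's formula to these jumps and concavity
to all others. It follows that $\sqrt{\mathsf A}$ has drift at most
$-c\,\mathsf B\mathsf A^{-3/2}$ while $\mathsf A>0$.
\end{proof}

\begin{cor}\label{cor:block}
If $\theta N\le2$, then $d(t)\le CN^3e^{-ct/N^2}$ and
$d_k(t)\le Ck^2e^{-ct/N^2}$.
\end{cor}

\begin{proof}
The first bound is \eqref{eq:crude}. For the second, $\mathsf A\le CkN$,
$\E\mathsf A_t\le CkNe^{-ct/N^2}$, and $\mathsf B\ge1$ while $\mathsf A>0$.
By Lemma \ref{lem:area}, the expected time from $t$ to coalescence is at
most $C(kN)^2e^{-ct/(2N^2)}$. Markov's inequality now bounds $d_k(t+N^2)$.
\end{proof}

\section{The Mallows measure}\label{sec:mallows}

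We use two standard descriptions of $\pi$. First, let $c_i$ be the rank of
$\sigma(i)$ among $\sigma(i),\dots,\sigma(N)$. The $c_i$ are independent,
with $\pi(c_i\le r)=[r]/[N-i+1]$ for $0\le r\le N-i+1$. Since
$\sigma(i)-i\le c_i-1$, symmetry gives, for all $p>1/2$ and integers $J$,
\begin{equation}\label{eq:displace}
\pi(|\sigma(i)-i|\ge J)\le2\lam^{-J},\qquad \E_\pi|\sigma(i)-i|\le2/\theta.
\end{equation}
Second, for each $k$ the $\xi_i$ are independent Bernoulli variables
conditioned on their sum. They are therefore negatively associated
\cite{JP}. In particular, the number $Y$ of particles (or of holes) in any
set satisfies
\begin{equation}\label{eq:NA}
\Var Y\le\E Y,\qquad \E e^{aY}\le\exp((e^a-1)\E Y)\quad(a\in\mathbb R).
\end{equation}
This applies to $Y=h(x,k)$.

\begin{lemma}\label{lem:moments}
Under $\pi$ we have $\E\lam^h\le2$, $\Var h\le\E h\le\hat k/w^2$ and
$\Var U\le C\hat k$. Also $\pi(\sigma(i)=v)\ge e^{-2}\lam^{-|i-v|}/N$.
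\end{lemma}

\begin{proof}
The solutions of $\A g=0$ are spanned by $\lam^{\pm x/2}$. Solving for $u$
gives, for $x\ge k$,
\[
\E\lam^h=1+w^{-2}\frac{(1-\lam^{-k})(1-\lam^{-(N-x)})}{1-\lam^{-N}}.
\]
For $x\le k$ exchange $x$ and $k$. In both cases
$\theta\E h\le\E\lam^h-1\le\min(1,\theta\hat k)/w^2$. By \eqref{eq:NA} and
Jensen's inequality,
\[
\Var\lam^h\le e^{(\lam^2-1)\E h}-e^{2\theta\E h}\le C\theta^2\E h,
\]
which gives the bound on $\Var U$.

Moving the card $v$ from position $j$ to position $i$ changes the number of
inversions by at most $|i-j|$. So
$\pi(\sigma(i)=v)\ge\lam^{-|i-j|}\pi(\sigma(j)=v)$. Average over $j$, and
use Jensen's inequality and \eqref{eq:displace} for $\sigma^{-1}$.
\end{proof}

Fix an integer $K$ with $\Lambda\le K\le N/2$, and let
$\X=\{\lfloor iN/K\rfloor:0\le i\le K\}$. This cuts the positions into
blocks of lengths between $N/(2K)$ and $2N/K$. Note that $\theta$ times a
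block length is at most $2$. We cut the labels at a set $\Y$, and treat two
cases together:
\[
\text{shuffle: }\ \Y=N-\X,\ n=N;\qquad
\text{exclusion with $k\le N/2$: }\ \Y=\{0,k,N\},\ n=k.
\]
The {\bf skeleton} $\bar h$ is the array of values of $h$ at the points of
$\X\times\Y$ interior to $[0,N]^2$. Put
\[
\mathsf s(x,y)=1+\sqrt n/w(x,y).
\]

\begin{lemma}\label{lem:shift}
The law of $\bar h$ under $\pi$ is within distance $CK^2/\mathsf s(x,y)$ of
its translate by the unit vector at $(x,y)$.
\end{lemma}

\begin{proof}
The skeleton is equivalent to the table $(n_{ij})$, where $n_{ij}$ counts
the cards of the $j$th label block that lie in the $i$th position block.
Sum over the arrangement of the label blocks inside each position block,
and over the order of the cards of each label block. This shows that a
table has probability proportional to
\[
\lam^{-\sum_{i<i',\,j>j'}n_{ij}n_{i'j'}}\prod_{i,j}\frac1{[n_{ij}]!},
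\qquad [r]!=[1]\cdots[r].
\]

Condition on all entries of $\bar h$ except $z=h(x,y)$. The four cells
around $(x,y)$ then contain $a_1-z$, $a_2-z$, $a_3+z$ and $a_4+z$ cards,
for some integers $a_i$. Let $m(z)$ be the least of these four numbers. The
conditional law $f$ of $z$ satisfies
\[
\rho(z):=\frac{f(z+1)}{f(z)}=\mathrm{const}\cdot\lam^{-2z}
\frac{[a_1-z][a_2-z]}{[a_3+z+1][a_4+z+1]}.
\]
Since $1\le[r+1]/[r]\le1+1/r$ and $\theta m(z)\le2$, we have
$1\le\rho(z-1)/\rho(z)\le e^{8/m(z)}$ whenever $m(z)\ge1$. So $f$ is
unimodal, and its distance from its unit translate is $f(z_*)$, where $z_*$
is a mode.

Let $m_*=m(z_*)$. For $0\le i\le\sqrt{m_*}/2$ we have
$m_*/2\le m(z_*+i)\le2m_*$, and therefore $f(z_*+i)\ge cf(z_*)$. Summing
over these $i$ gives $f(z_*)\le C/\sqrt{1+m_*}$, and also
\[
\sum_z\frac{f(z)}{1+m(z)}\ge\frac{cf(z_*)}{\sqrt{1+m_*}}\ge c'f(z_*)^2.
\]
The square of the distance in the lemma is thus at most
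$C\sum\E(1+n_{ij})^{-1}$, where the sum is over the four cells.

Write $w=w(x,y)$. The label block of such a cell has at least $n/(2K)$
labels within $2N/K$ of $y$. So $\E n_{ij}\ge cn/(K^2w^2)$ by Lemma
\ref{lem:moments}. Up to a constant, $n_{ij}$ is a signed sum of the values
of $h$ at the vertices of the cell. Each of these either vanishes
identically or is taken within $2N/K$ of $(x,y)$ in both coordinates. So
$\Var n_{ij}\le Cn/w^2$. Chebyshev's inequality gives
$\E(1+n_{ij})^{-1}\le CK^4w^2/n$. The distance is therefore at most
$\min(1,CK^2w/\sqrt n)$, which implies the lemma.
\end{proof}

\section{Censoring and the skeleton}\label{sec:censor}

We keep the two cases of Section \ref{sec:mallows}, and write $P_t$ and
$\pi$ for the semigroup and stationary measure in either case. Let
$s_0=C_0N^2K^{-2}\log n$, where $C_0$ is a large absolute constant.

\begin{lemma}\label{lem:skeleton}
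For every $t$ there is an increasing set $A$ of integer arrays such that
\[
\|\delta_\top P_{t+2s_0}-\pi\|\le\P(\bar h^\top_t\in A)-\pi(\bar h\in A)+C/n.
\]
\end{lemma}

\begin{proof}
Censor the updates at the points of $\X$. The blocks then evolve
independently, and the limiting kernel $Q$ resamples the arrangement of
each block according to $\pi$. By Corollary \ref{cor:block}, the censored
kernel at time $s_0$ is within $C/n$ of $Q$ from every state.

For the shuffle, censor during the first and the last $s_0$ units of time.
By Lemma \ref{lem:censor} it is enough to bound $\|\nu-\pi\|$ for
$\nu=\delta_\top QP_tQ$. By reversibility, $\nu$ has density
\[
f(\sigma)=\frac{(QP_t)(\sigma,\mathcal T)}{\pi(\mathcal T)},\qquad
\mathcal T=\{H(x,N-x)=N\text{ for all }x\in\X\}.
\]
Here $\mathcal T$ is the set of decks whose blocks hold the same cards as
those of $\top$. For exclusion, censor only at the end. Then
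$\nu=\delta_\top P_tQ$, and the same formula holds with
$\mathcal T=\{\top\}$.

We claim that $f$ is an increasing function of $\bar h$. Sorting every
block of $\sigma$ increasingly does not change $Q(\sigma,\cdot)$. After
sorting, if $x'\le x\le x''$ with $x',x''$ consecutive in $\X$, and
$y\in\Y$, then
\[
H(x,y)=\max\big(H(x',y)-(x-x'),\ H(x'',y)-(x''-x)\big).
\]
So ordered skeletons give ordered paths $H(\cdot,y)$ for all $y\in\Y$. The
canonical coupling, censored or not, preserves this order, and $\mathcal T$
is increasing in these paths. This proves the claim.

Let $A$ be the set of arrays that dominate the skeleton of some state with
$f>1$. Then $\|\nu-\pi\|=\nu(\bar h\in A)-\pi(\bar h\in A)$. The final $Q$
does not change the skeleton, and $\top$ is maximal. Hence
$\nu(\bar h\in A)\le\P(\bar h_t^\top\in A)$.
\end{proof}

\begin{lemma}\label{lem:upper}
If $\Delta_t\le\eta\,\mathsf s$ at all points of the skeleton, then
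\[
\|\delta_\top P_{t+2s_0}-\pi\|\le CK^4\sqrt\eta+C/n.
\]
For exclusion the same bound holds from $\bot$.
\end{lemma}

\begin{proof}
Let $D$ be the integer array $\lfloor\sqrt\eta\,\mathsf s\rfloor$. In the
canonical coupling $h^\top_t-h^\pi_t$ is nonnegative, with mean at most
$\Delta_t$. By Markov's inequality, $\bar h^\top_t\le\bar h^\pi_t+D$ except
with probability $K^2\sqrt\eta$. As $A$ is increasing,
\[
\P(\bar h^\top_t\in A)\le\pi(\bar h+D\in A)+K^2\sqrt\eta.
\]
Translate by $D$ one unit at a time. Lemma \ref{lem:shift} gives
\[
\pi(\bar h+D\in A)-\pi(\bar h\in A)\le CK^2\sum D/\mathsf s\le CK^4\sqrt\eta.
\]
For exclusion from $\bot$, reverse the order here and in Lemma
\ref{lem:skeleton}, taking $\mathcal T=\{\bot\}$.
\end{proof}

\section{A lower bound}\label{sec:lower}

We use a localized version of Wilson's second moment method \cite{Wilson}.
Let $N$ be large, $\theta\le N^{-1/2}$ and $k\le N/2$. Fix an integer
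$x_*\in[k,N-k]$ such that $w_*:=w(x_*,k)\le\sqrt k$. Put
\[
\phi(y)=\sin\frac{\pi y}N,\qquad g_0(y)=\lam^{-2|y-x_*|},\qquad
\psi_r=G_r(\phi g_0)=e^{-\gamma r}\phi g_r,
\]
where the last equality defines $g_r$.

Then $g_r(y)=\E_yg_0(Y_r)$, where $Y$ jumps from $y$ to $y\pm1$ at rate
$\sqrt{pq}\,\phi(y\pm1)/\phi(y)$. Since $\phi$ is log-concave, the up rate
decreases in $y$ and the down rate increases. So two copies of $Y$ started
at neighbors can be coupled to stay within distance $1$. Hence
\begin{equation}\label{eq:loglip}
\lam^{-2}\le g_r(y+1)/g_r(y)\le\lam^2.
\end{equation}

\begin{lemma}\label{lem:lower}
Let
\[
\Sigma=\sqrt k\,\Lambda^{-1}\lam^{N/2}e^{-\gamma t}
\min_{t\le r\le t+1/\gamma}g_r(N-k).
\]
If $\Sigma\to\infty$ and $\mu^2t(\theta+1/\Sigma)\to0$, then $d_k(t)\to1$.
\end{lemma}

\begin{proof}
Start from $\top$, write $\langle\cdot,\cdot\rangle$ for the sum over
$0<y<N$, and consider the martingale $M_s=\langle\psi_{t-s},U_s\rangle$. By
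\eqref{eq:Utop} and $\phi(N-k)\ge2k/N$,
\[
S:=M_0=q\lam^{N/2}\int_t^\infty\psi_r(N-k)\,dr\ge c\,\Sigma\sqrt k/\mu.
\]
Under $\pi$ the statistic $\langle\psi_0,U\rangle$ has mean $0$. By Lemma
\ref{lem:moments} its standard deviation is at most $C\sqrt k/\mu=o(S)$. So
it suffices to show that $M_t>S/2$ w.h.p.

Write $\psi=\psi_{t-s}$ and $Z=Z_s$. The predictable quadratic variation of
$M$ grows at rate at most
\begin{equation}\label{eq:qv}
\Big(\max_y\psi(y)Z(y)\Big)\sum_{y\text{ a corner}}\psi(y)Z(y).
\end{equation}
Let $l=\lceil1/(8\mu)\rceil$. By \eqref{eq:loglip}, both $g_r$ and $Z$ vary
by bounded factors over distances $2l$. We will also use that $G_rg\le g$
whenever $g\ge0$ on $[0,N]$ and $\A g=0$.

For the first factor in \eqref{eq:qv}, compare $y$ with the next $l$ sites
in the direction of $N/2$. This gives
\[
\psi(y)Z(y)\le C\mu\langle\psi,Z\rangle\le C\mu W_s,\qquad
W_s:=(\lam-1)M_s+\langle\psi_0,u\rangle.
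\]
The process $W$ is a nonnegative martingale. Since $u\le2w$, we have
$W_0\le C(\theta S+w_*/\mu)$.

For the second factor, put
\[
V(y)=\frac{Z(y)-\lam^{(y-k)/2}}{\lam-1}=\sum_{i>y}\xi_iZ(i)\lam^{(y-i)/2},
\qquad v(y)=k\lam^{(k-y)/2}.
\]
A corner at $y$ has a particle at some $i\in\{y,y+1\}$. If $y\ge l$,
concavity of $\phi$ gives
\[
\psi(y)Z(y)\le C\mu Z(i)\sum_{y-l\le z<y}\psi(z)\lam^{(z-i)/2}.
\]
These corners therefore contribute at most $C\mu\langle\psi,V\rangle$. The
sum of $Z$ over the corners $y<l$ is at most $CV(0)\le Cv(0)$. For such
$y$, comparison with the sites of $[l,2l]$ gives
$\psi(y)v(0)\le C\mu\langle\psi,v\rangle$. So the second factor is at most
$C\mu\langle\psi,V+v\rangle$. Now $V=U+\E_\pi V$, and $\E_\pi V\le v$ by
the maximum principle. Hence
\[
\E\langle\psi,V+v\rangle\le S+2\langle\psi_0,v\rangle\le S+Ck/(\mu w_*).
\]

Stop $M$ when $W$ exceeds $RW_0$. This happens with probability at most
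$1/R$. The variance of the stopped martingale, divided by $S^2$, is at most
\[
CR\mu^2t\Big(\theta+\frac{w_*}{\Sigma\sqrt k}\Big)
\Big(1+\frac{\sqrt k}{\Sigma w_*}\Big)\le CR\mu^2t\,(\theta+3/\Sigma),
\]
because $1\le w_*\le\sqrt k\le1/\theta$. Let $R\to\infty$ slowly and apply
Chebyshev's inequality.
\end{proof}

\section{Gaussian approximation for weak bias}\label{sec:gauss}

In this section $\theta N=o(\log N)$, so that $\lam^N=N^{o(1)}$. Fix
$\chi_0\in(0,\infty)$ and define $t$ by $\chi(t)=\chi_0$. The term $j=1$ in
$\chi$ gives $\gamma t\ge\frac12\log N-O(1)$, so $t\ge cN^2/\log N$. Using
$\gamma_j-\gamma\asymp(j^2-1)/N^2$ we then get
\begin{equation}\label{eq:time}
e^{-\gamma t}=N^{-1/2+o(1)},\qquad t=N^{2+o(1)},\qquad
\sum_j\gamma_j^2e^{-2\gamma_jt}\le N^{-5+o(1)}.
\end{equation}
Let $\mathbf m=\E U^\top_t$. We use the skeleton of the shuffle, and a bar
denotes restriction to its points.

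\begin{lemma}\label{lem:cov}
Under $\pi$, $\Cov(U(x,k),U(x',k'))=\kappa\,\G(x,x')\G(k,k')$, where
$\kappa=pq/[N-1]$.
\end{lemma}

\begin{proof}
If $x\ne x'$, then $U(x',k')$ is invariant under $R_x$. It is therefore
uncorrelated with $R_xU(x,k)-U(x,k)=\A U(x,k)$. So the covariance has the
form $\G(x,x')F(x';k,k')$. Symmetry of the covariance gives
$F(x';k,k')=F(x;k',k)$ for all $x,x'$, so $F$ does not depend on its first
argument. Inverting $\sigma$ shows that $F$ is a multiple of $\G$.

To find the constant, note that $U(1,1)$ is the indicator of
$\sigma(1)\ne1$, centered. Its variance is $[N-1]/(\lam[N]^2)$. Also
$\G(1,1)=[N-1]/(p[N])$.
\end{proof}

\begin{lemma}\label{lem:fisher}
There is $K=N^{o(1)}$ with $K\ge\log^2N$ for which the covariance matrix
$\mathbf C$ of $\bar U$ under $\pi$ has least eigenvalue at least
$N^{1-o(1)}$, and
$\bar{\mathbf m}^T\mathbf C^{-1}\bar{\mathbf m}\to\chi_0$.
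\end{lemma}

\begin{proof}
Let $J$ be the matrix of the reflection $x\mapsto N-x$. It commutes with
$\A$. By \eqref{eq:Utop}, $\mathbf m=q\lam^{N/2}G_t\G J$ as a matrix. Put
\[
a=\kappa^{-1}q\lam^{N/2}G_t\G^{-1}J,\qquad \ell=\sum_{x,k}a(x,k)U(x,k).
\]
Lemma \ref{lem:cov} gives $\Cov(\ell,U)=\kappa\G a\G=\mathbf m$, and
\[
\Var\ell=\sum_{x,k}a(x,k)\mathbf m(x,k)
=\kappa^{-1}q^2\lam^N\operatorname{tr}G_{2t}=\chi(t).
\]
Thus $\bar{\mathbf m}^T\mathbf C^{-1}\bar{\mathbf m}$ is the squared norm
of the projection of $\ell$ on the span of $\bar U$ in $L^2(\pi)$. We must
show that $\ell$ is close to this span.

By Cauchy--Schwarz and \eqref{eq:time}, $\sum|a(x,k)|\le N^{-1/2+o(1)}$.
The form $-\A$ dominates a constant multiple of the Dirichlet Laplacian. So
Lemma \ref{lem:cov} gives
\[
\Var(U(x,k)-U(x',k'))\le N^{o(1)}(|x-x'|+|k-k'|).
\]
Replace each $U(x,k)$ in $\ell$ by the value at a nearest point of
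$\X\times\Y$. This changes $\ell$ by at most $BK^{-1/2}$ in $L^2$, where
$1\le B=N^{o(1)}$ does not depend on $K$. Take
$K=\lceil B^2\log^2N\rceil$.

Finally let $v$ be supported on the interior points of $\X$, and let $g$ be
its linear interpolation. Then $\langle g,-\A g\rangle\le C|v|^2K/N$, since
$K\ge\theta N$. Hence
\[
\langle v,\G v\rangle\ge\langle v,g\rangle^2/\langle g,-\A g\rangle
\ge c|v|^2N/K.
\]
The same holds on $\Y$. By Lemma \ref{lem:cov} the least eigenvalue of
$\mathbf C$ is at least $c\kappa N^2/K^2$.
\end{proof}

Fix this $K$. We will use Yurinskii's coupling \cite[Chapter 10]{Pollard}.
Let $Y$ be a sum of independent centered vectors $Y_i\in\mathbb R^d$, let
$r>0$, and put $B=dr^{-3}\sum\E|Y_i|^3$. Then $Y$ can be coupled with a
centered Gaussian vector $\Gamma$ of the same covariance so that
$\P(|Y-\Gamma|>3r)\le CB(1+|\log B|)$.

\begin{lemma}\label{lem:clt}
Under $\pi$, $\bar U$ can be coupled with a centered Gaussian vector
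$\Gamma$ so that $|\bar U-\Gamma|_\infty\le N^{0.46}$ w.h.p. The covariance
$\mathbf C'$ of $\Gamma$ lies between $(1-o(1))\mathbf C$ and
$(1+o(1))\mathbf C$.
\end{lemma}

\begin{proof}
Fix $k$. Let $n_x=\#\{i>x:\sigma(i)\le k\}$, so that
$n_x=n_{x-1}-1_{\{c_x\le n_{x-1}\}}$. The variables
$V_x=(\lam^{n_x}-1)/(\lam-1)$ satisfy
\[
V_x=\Big(1-\frac1{[N-x+1]}\Big)V_{x-1}-\zeta_x(n_{x-1}),\qquad
\zeta_x(r)=\lam^{r-1}\big(1_{\{c_x\le r\}}-\pi(c_x\le r)\big).
\]
Also $U(x,k)=\lam^{(x-k)/2}(V_x-\E V_x)$. So $U(x,k)$ is a linear
combination of the martingale differences $\zeta_i(n_{i-1})$, $i\le x$,
with deterministic coefficients bounded by $N^{o(1)}$.

Replace each $n_{i-1}$ by $\lfloor\E n_{i-1}\rfloor$. We have
$\Var n_{i-1}\le N$ and
\[
\E(\zeta_i(r)-\zeta_i(r'))^2\le N^{o(1)}|r-r'|/(N-i+1).
\]
The error is again a sum of martingale differences, so its variance is at
most $N^{1/2+o(1)}$.

Doing this at all points of the skeleton approximates $\bar U$ by a sum
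$Y$ of $N$ independent centered vectors, the $i$th depending only on $c_i$.
Their dimension and their lengths are at most $N^{o(1)}$. Apply Yurinskii's
coupling with $r=N^{0.4}$. The covariances of $Y$ and $\bar U$ differ by at
most $N^{3/4+o(1)}$ in norm, which is negligible by Lemma \ref{lem:fisher}.
\end{proof}

\begin{lemma}\label{lem:diff}
In the canonical coupling, uniformly in $x$ and $k$,
\[
\E\big(U^\top_t(x,k)-U^\pi_t(x,k)-\mathbf m(x,k)\big)^2\le N^{0.9+o(1)}.
\]
\end{lemma}

\begin{proof}
Fix $k$ and let $D_s=U^\top_s-U^\pi_s$. Then
$0\le h_s^\top-h_s^\pi\le D_s\le N^{1+o(1)}$. By \eqref{eq:heat} and
\eqref{eq:time}, $\E D_s(y)\le N^{0.6+o(1)}$ for $s\ge0.8t$. A
{\bf discrepancy} is a site occupied in exactly one of the two exclusion
processes, and its sign records which one. Let $\mathcal N_s$ be the number
of discrepancies. We first show that
\begin{equation}\label{eq:disc}
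\E\mathcal N_s\le N^{0.8+o(1)}\qquad\text{for }s\ge0.9t.
\end{equation}

Discrepancies are never created. A discrepancy moves to a neighboring site
without one at rate $p$ or $q$. Two neighbors of opposite sign disappear
when their bond is updated. When the bond between two neighbors of equal
sign is updated, we exchange their names with probability $1/2$.

At a time $s\ge0.8t$, cut the segment into windows of length at most
$l=\lceil N^{0.8}\rceil$, using $\lceil N/l\rceil$ windows. In each window
match as many pairs of opposite sign as possible. The number left unmatched
in a window is at most the sum of $D_s$ at its two ends. So the expected
total number left unmatched is at most $N^{0.8+o(1)}$.

Count the disappearance of either member of a pair as a jump of their
distance to $0$. This distance is then dominated by a walk that steps up at
rate $2p$ and down at rate $2q$. Since $bl\to0$, it reaches $0$ within time
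$l^2$ with probability at least $c$. Therefore
\[
\E\mathcal N_{s+l^2}\le(1-c')\E\mathcal N_s+N^{0.8+o(1)}.
\]
Iterating $0.1t/l^2=N^{0.4+o(1)}$ times proves \eqref{eq:disc}.

An update at $y$ changes $D(y)$ by at most $N^{o(1)}$. If neither $y$ nor
$y+1$ is a discrepancy, the two heights move together. The change is then
at most $(\lam-1)D(y)$, and its square is at most $N^{-1+o(1)}D(y)$. Apply
these bounds to the martingale $s\mapsto G_{t-s}D_s(x)$, and use
\eqref{eq:heat}. We get
\[
\E(D_t(x)-G_tD_0(x))^2\le N^{o(1)}\int_0^t\frac{e^{-2\gamma r}}{1+r}
\Big(\E\mathcal N_{t-r}+\max_y\E D_{t-r}(y)\Big)dr.
\]
The range $r\le0.1t$ contributes at most $N^{0.8+o(1)}$. On the rest
$e^{-2\gamma r}\le N^{-0.1+o(1)}$, so it contributes at most
$N^{0.9+o(1)}$. Finally $G_tD_0-\mathbf m=-G_tU^\pi_0$ has $L^2$ norm at
most $N^{o(1)}$ at each point, by \eqref{eq:heat} and Lemma
\ref{lem:moments}.
\end{proof}

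\section{Proof of Main Results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:window}]
For the upper bound take $K=\lceil\Lambda\sqrt{\log N}\rceil$, so that
$s_0=O(1/\gamma)$. By \eqref{eq:Delta}, Lemma \ref{lem:upper} applies with
$\eta=C\sqrt N\lam^{N/2}e^{-\gamma t}$. Choose $t$ so that $\eta=K^{-10}$.
With Lemma \ref{lem:worst} this gives $d(t+2s_0)\to0$.

For the lower bound take $k=\lfloor N/2\rfloor$ and $x_*=N-k$ in Section
\ref{sec:lower}. The chain $Y$ is reversible for the probability measure
$\varpi$ proportional to $\phi^2$. By \eqref{eq:loglip},
$g_0g_r\le g_r(x_*)$ everywhere. Hence
\[
g_r(x_*)\ge\varpi(g_0g_r)=\varpi(g_{r/2}^2)\ge\varpi(g_0)^2\ge c\Lambda^{-2}.
\]
Choose $t$ so that
$\sqrt N\lam^{N/2}e^{-\gamma t}=\Lambda^3(\Lambda+\log N)^2$. Then
$\Sigma\ge c(\Lambda+\log N)^2$ and $\mu^2t\le C(\Lambda+\log N)$. As
$\theta=o(N^{-1/2})$, Lemma \ref{lem:lower} gives $d(t)\to1$.

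Together these show that
$2\gamma\tau(\eps)=\theta N+\log N+O(\log(\Lambda+\log N))$. Now use
\eqref{eq:taylor}.
\end{proof}

To pass from fixed $p$ to convergent sequences $p_N$ we need one more
lemma. It uses an exponential distance, as in \cite{GPR}.

\begin{lemma}\label{lem:compare}
Let $\delta>0$ and $1/2+\delta\le p_1\le p_2\le1$. Write $d^{(i)}$ for the
distance with parameter $p_i$. Then
$d^{(2)}(t+C_\delta\log N)\le d^{(1)}(t)+C_\delta/N$ for all $t$.
\end{lemma}

\begin{proof}
Start both shuffles at $\top$, and couple the coins so that heads for $p_1$
implies heads for $p_2$. By \eqref{eq:update} the second deck stays below
the first. Let $J=\lceil C_\delta\log N\rceil$. By \eqref{eq:displace},
except with probability $d^{(1)}(t)+2/N$, no card of the first deck is
displaced by $J$ or more at time $t$. In that case
$H(x,k)\le\max(|x-k|,2J)$ for both decks.

Now consider the canonical coupling for $p=p_2$. Let $\rho=\min(\lam,9)$
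and $D=\rho^{H^\top/2}-\rho^{H^\bot/2}$. On the event above, $D\le\rho^J$
at time $t$. Since $q\rho^{1/2}\le p\rho^{-1/2}$, \eqref{eq:update} shows
that the mean of $D(x,k)$ after an update at $x$ is at most
\[
p\rho^{-1/2}\big(D(x-1,k)+D(x+1,k)\big).
\]
Also $2p\rho^{-1/2}\le\max(\sqrt{1-4\delta^2},2/3)<1$. So $\max\E D$ decays
exponentially, at a rate depending only on $\delta$. Nonzero values of $D$
are at least $\rho-1$, and a union bound completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By passing to subsequences we may assume that one of three cases holds.

If $b\le N^{-2/3}$, apply Theorem \ref{thm:window}.

If $N^{-2/3}<b\to0$, the claim is that $\tau(\eps)\sim2N/b$. The upper
bound follows from \eqref{eq:crude} and \eqref{eq:taylor}. The lower bound
is \eqref{eq:LL2} with $k=\lfloor N/2\rfloor$.

If $p_N\to p_\infty>1/2$, the claim is again that $\tau(\eps)\sim2N/b$.
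Apply Lemma \ref{lem:compare} to the pairs $(p_\infty-\eta,p_N)$ and
$(p_N,\min(1,p_\infty+\eta))$. Use \eqref{eq:LL1} for the two fixed
parameters, and let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:discrete}]
Let $d'(j)$ be the distance after $j$ steps, and let $\Pi$ be Poisson with
mean $(N-1)t$. Then
\[
\P(\Pi\le j)\,d'(j)\le d(t)\le d'(j)+\P(\Pi<j).
\]
The second inequality holds because $d'$ is nonincreasing. For the first,
Lemma \ref{lem:worst} shows that $d'(j)$ is attained from $\top$, and hence
on an increasing event. By the proof of Lemma \ref{lem:censor}, the
probability of this event decreases with the number of steps to its
stationary value. Both inequalities extend to $p=1$ by continuity. Since
$\Pi$ is concentrated, the corollary follows from Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:profile}]
We use the notation of Section \ref{sec:gauss}, and put $r=N^{0.46}$. The
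skeleton has $N^{o(1)}$ points. So Lemmas \ref{lem:clt} and \ref{lem:diff}
give a coupling in which, w.h.p.,
\[
|\bar U^\pi_t-\Gamma|_\infty\le r,\qquad
|\bar U^\top_t-\Gamma-\bar{\mathbf m}|_\infty\le2r.
\]
The distance between the laws of $\Gamma$ and $\Gamma+v$ is
$\erf(\sqrt{v^T\mathbf C'^{-1}v/8})$.

Each coordinate of $\bar U$ is a strictly increasing function of the same
coordinate of $\bar h$. So the set $A$ of Lemma \ref{lem:skeleton}
corresponds to an increasing set $A'$ of real arrays. With Lemma
\ref{lem:worst} we obtain
\[
d(t+2s_0)\le\P(\Gamma+\bar{\mathbf m}+2r\mathbf 1\in A')
-\P(\Gamma-r\mathbf 1\in A')+o(1)\le\erf(\sqrt{\chi_0/8})+o(1).
\]
The last step uses Lemma \ref{lem:fisher}, which also gives
$r^2\mathbf 1^T\mathbf C'^{-1}\mathbf 1\to0$.

For the lower bound let $v=\mathbf C'^{-1}\bar{\mathbf m}$. By Lemma
\ref{lem:fisher}, $|v|_1\le N^{-1/2+o(1)}=o(1/r)$. So $v^T\bar U$ is
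asymptotically normal with variance $\chi_0$. Its limiting mean is $0$
under $\pi$, and $\chi_0$ at time $t$ from $\top$. The event
$\{v^T\bar U>\chi_0/2\}$ shows that
$d(t)\ge\erf(\sqrt{\chi_0/8})-o(1)$.

The function $\log\chi$ is convex and decreasing, and
$\log\chi(0)=O(\log N)$. So its slope after time $t$ is $O(\log N/t)$.
Since $K\ge\log^2N$, we have $s_0\log N/t\to0$, and therefore
$\chi(t+2s_0)\to\chi_0$. As $\chi_0$ was arbitrary and both $d$ and $\chi$
are monotone, the uniform convergence follows. For $p=1/2$ we have
$\chi(N^2(\log N+s)/\pi^2)\to e^{-s}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
Put $L=\log k$, $t=TN^2/L$ and $\delta=(1-2\alpha-\frac1{2\beta})_+$, and
define
\[
F(T)=\frac12+\beta-\frac{\beta^2T}2-\frac{\delta^2}{2T}.
\]
The function $F$ is positive at $1/\beta$ and strictly decreasing on
$[1/\beta,\infty)$. Its zero there is $T_*$. Note that $\Lambda\asymp L$,
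$\lam^{N/2}=k^{\beta+o(1)}$ and $e^{-\gamma t}=k^{-\beta^2T/2+o(1)}$.

\medskip\noindent{\bf The lower bound.}
Let $1/\beta<T<T_*$ and $x_*=\lfloor\min(N-k,k+L/\theta)\rfloor$. Then
$w_*\le\sqrt k$ and $(N-k-x_*)/N\to\delta$. We claim that, uniformly for
$t\le r\le t+1/\gamma$,
\begin{equation}\label{eq:gr}
g_r(N-k)\ge k^{-\delta^2/(2T)-o(1)}.
\end{equation}
Given this, $\Sigma\ge k^{F(T)-o(1)}$ and $\mu^2t=O(L)$. So $d_k(t)\to1$ by
Lemma \ref{lem:lower}.

To prove \eqref{eq:gr}, let $X$ jump to each neighbor at rate $\sqrt{pq}$.
Since $\phi\le1$ and $\gamma\ge1-2\sqrt{pq}$,
\[
g_r(y)\ge\E_y[\psi_0(X_r);\ X\text{ stays in }(0,N)\text{ up to time }r].
\]
Fix a small $\eta>0$. Choose $y_1,y_2\in[2\eta N,N-2\eta N]$ within
$3\eta N$ of $N-k$ and $x_*$ respectively. Start $X$ at $y_1$ and tilt it
exponentially to have drift $(y_2-y_1)/r$. With probability at least $1/2$
the tilted walk stays within $C\sqrt r=o(N)$ of the straight line to $y_2$.
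On this event the likelihood ratio is $\exp(-(y_1-y_2)^2/(2r)+o(L))$, and
$\psi_0(X_r)\ge k^{-O(\eta)-o(1)}$. By \eqref{eq:loglip}, moving from $y_1$
to $N-k$ costs a factor $k^{-O(\eta)}$. Now let $\eta\to0$.

\medskip\noindent{\bf The upper bound from $\top$ and $\bot$.}
Let $T>T_*$. For $|a|\le\theta/2$ we have
$\lam^{-|N-k-y|/2}\le e^{a(y-N+k)}$ and
\[
\sum_yG_t(x,y)e^{ay}\le\exp\big(ax+t(2\sqrt{pq}\cosh a-1)\big)
=\exp\big(ax+t(a^2-b^2)/2+o(1)\big).
\]
As $T>1/\beta$, we may take $a=(N-k-x)/t$. Writing $z=x/N$, we get from
\eqref{eq:Delta}
\[
\log_k\frac{\Delta_t(x)}{\mathsf s(x)}\le
1-\max\big(\beta|z-\alpha|,\tfrac12\big)+\beta-\frac{\beta^2T}2
-\frac{(1-\alpha-z)^2}{2T}+o(1).
\]
The right side is at most $F(T)+o(1)$. This is clear if $\delta=0$ or
$z\le1-\alpha-\delta$. In the remaining range its derivative in $z$ is
$-\beta+(1-\alpha-z)/T<0$.

Take $K=\lceil L^2\rceil$, so that $s_0=o(t)$, and put $t_1=t+2s_0$. We
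have shown that $\Delta\le k^{-\eta}\mathsf s$ at times $t$ and $t_1$, for
some $\eta>0$. By Lemma \ref{lem:upper}, the processes started from $\top$
and $\bot$ are within $o(1)$ of $\pi$ at all times after $t_1$.

\medskip\noindent{\bf Regular configurations.}
Lemma \ref{lem:worst} does not apply to exclusion, so other initial states
need a further argument. Let $M=L^5$. Call a configuration {\bf regular} if
\begin{enumerate}
\item $\lam^{h(x)}\le M$ for all $x$, and $h(x)=0$ whenever $w(x)^2>kM$;
\item $|h(x)-\E_\pi h(x)|\le M\mathsf s(x)$ for all $x$;
\item every run of particles or of holes that ends at a corner $y$ (on
either side) has length at most $MNw(y)^2/k$.
\end{enumerate}
Under $\pi$ these hold w.h.p. Indeed, $h$ is monotone on each side of $k$.
So the first condition needs checking at only three points, where Lemma
\ref{lem:moments} and Markov's inequality apply. For the second, choose
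$O(k)$ points, including $0,k,N$, between which $\E_\pi h$ changes by at
most $2$. At each of them \eqref{eq:NA} shows that
$|h-\E h|\le cM(1+\sqrt{\E h})$ except with probability $2e^{-c'M}$.
Monotonicity extends the bound to all $x$.

For the third condition, give site $i$ the weight $k/(N\Lambda w(i)^2)$. By
Lemma \ref{lem:moments}, both $\pi(\xi_i=0)$ and $\pi(\xi_i=1)$ are at
least $c$ times this weight. Cut the segment into at most $k$ intervals of
weight between $L^2$ and $L^2+1$, and a remainder of smaller weight. By
\eqref{eq:NA}, w.h.p.\ each of these intervals contains both a particle and
a hole. A run violating the third condition has weight at least
$cM/\Lambda^2\ge c'L^3$, so it would contain one of the intervals.

\medskip\noindent{\bf Coalescence.}
Use the coupling of Lemma \ref{lem:area}. At each time after $t_1$, both
$H$ and $H'$ are regular with probability $1-o(1)$. Suppose they are, and
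let $I=\{x:H(x)<H'(x)\}$. For $x\in I$, the first two conditions give
$w\mathsf s\le2\sqrt{kM}$ and
\begin{equation}\label{eq:term}
\frac{Z'(x)-Z(x)}{\lam-1}\le Mw(x)(h'(x)-h(x))\le4M^{5/2}\sqrt k.
\end{equation}
Every component of $I$ contains a corner of $H$, so the third condition
gives $|I|\le3MN\mathsf B/k$. When $I$ is not empty, it follows that
\[
\mathsf B\mathsf A^{-3/2}\ge cM^{-5}k^{1/4}N^{-3/2}.
\]

At time $t_1$, sum the middle term of \eqref{eq:term} over the $x$ with
$w(x)^2\le kM$. The sum has mean at most $2M^{3/2}Nk^{1/2-\eta}$. So
$\mathsf A_{t_1}\le Nk^{1/2-\eta/2}$ w.h.p. Given this, Lemma
\ref{lem:area} bounds the expected time after $t_1$ during which the paths
are regular and distinct by
\[
CM^5N^2k^{-\eta/4}=o(N^2/L^2).
\]
The expected time in $[t_1,t_1+N^2/L^2]$ during which one of them is not
regular is also $o(N^2/L^2)$. Hence they have coalesced w.h.p.\ by time
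$t_1+N^2/L^2=(1+o(1))t$. All other copies lie between them, so
$d_k((1+o(1))t)\to0$.
\end{proof}

We end with a comment on what remains open. The profile of the shuffle is
Gaussian for $bN=o(\log N)$ by Theorem \ref{thm:profile}, and Tracy--Widom
for fixed $p\ne1/2$ by \cite{Zhang}. In between we have proved cutoff but
have not found the profile. We expect it to stay Gaussian for
$b\ll N^{-1/3}$, and to be described by the KPZ equation when $b$ is of
order $N^{-1/3}$.

\end{document}
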